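\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{complem}[thm]{Complement}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{notation}[thm]{Notation}
\newtheorem{comments}[thm]{Comments}
\numberwithin{equation}{thm}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\cx}{{\mathcal X}}
\newcommand{\cy}{{\mathcal Y}}
\newcommand{\cz}{{\mathcal Z}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\nm}{\operatorname{Nm}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ddiv}{\operatorname{div}}

\begin{document}

\title{Calabi--Yau varieties without semi-stable extensions}
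\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In residue characteristic $0$, every Calabi--Yau variety over a discretely valued field has, after a finite extension, a locally stable model with trivial canonical class. We show that this fails in every residue characteristic $p>0$, in equal and in mixed characteristic. The examples are smooth, and for $p=2,3,5$ they include classical Calabi--Yau threefolds over number fields. After any base change they have exactly one minimal model. It is purely log terminal, but its special fiber is not $S_2$.
\end{abstract}

\maketitle

Let $X$ be a smooth, projective variety with nef canonical class over the quotient field of a discrete valuation ring. The semi-stable extension problem asks for a finite base change after which $X$ extends to a projective, locally stable family with nef canonical class. This is the existence part of the valuative criterion of properness for moduli of minimal models.

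Koll\'ar, Nicaise and Xu \cite{KNX} solved the problem in residue characteristic $0$ when $K_X$ is semi-ample, with Calabi--Yau varieties as their main application. For arithmetic purposes one wants the same result over $p$-adic fields and over $\overline{\mathbb F}_p((t))$. One could hope that only resolution of singularities and the Minimal Model Program are missing there. We prove that the statement itself is false, for every $p$.

The closest earlier work concerns pairs of general type in equal characteristic. Koll\'ar \cite{Kol23a} found stable families whose special fiber is not $S_2$. In his $3$-dimensional examples the general fiber is singular. His examples with smooth general fiber start in dimension $5$ and do not lift to characteristic $0$. Posva \cite{Pos} used $\alpha_p$-quotients to obtain local examples with smooth general fiber, and stable families of pairs with klt general fiber. For Calabi--Yau threefolds, Chmiel and Oczko \cite{CO} showed that good reduction is not detected by cohomology; this rules out smooth models, not locally stable ones.

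For Calabi--Yau varieties one bad model is not enough, since minimal models are usually far from unique. Moreover, log canonicity can be lost under wild base change \cite{HZ, BP}. We therefore estimate all discrepancies, over all finite extensions at once, directly on valuations. No resolution is used.

\begin{notation}[Extension problem]\label{setup}
Let $R$ be an excellent, henselian, discrete valuation ring with uniformizer $t$, quotient field $K$ and algebraically closed residue field $k$ of characteristic $p>0$. The characteristic of $K$ is $0$ or $p$. For a finite extension $K'/K$, let $R'$ be the integral closure of $R$ and $\varpi$ a uniformizer of $R'$.

Let $X$ be a smooth, projective $K$-variety. A {\it minimal model} of $X$ over $R'$ is a normal, flat, projective $R'$-scheme $\cz$ with generic fiber $X_{K'}$ and special fiber $Z_0=(\varpi=0)$, such that
\begin{enumerate}
\item $K_{\cz}$ is $\q$-Cartier and nef, and
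\item $(\cz,Z_0)$ is log canonical.
\end{enumerate}
We call it {\it locally stable} if, in addition,
\begin{enumerate}\setcounter{enumi}{2}
\item $Z_0$ satisfies Serre's condition $S_2$.
\end{enumerate}
Discrepancies are computed on all normal birational models, as in \cite{Kol13}. In residue characteristic $0$, condition (2) implies (3) and is equivalent to $Z_0$ being semi-log-canonical \cite[2.3]{Kol23b}. So there we recover the notion used in \cite{KNX}.
\end{notation}

\begin{thm}[Failure of semi-stable extension]\label{main.thm}
Let $R$ be as in Notation \ref{setup} and let $N\geq 4$ be an even multiple of $p-1$. There is a smooth, projective, geometrically connected $K$-variety $X$ of dimension $n=N-1$ such that
\begin{enumerate}
\item $\omega_X\cong\o_X$ and $\pi_1(X_{\bar K})\cong \z/p$,
\item if $K$ has characteristic $0$ then $H^i(X,\o_X)=0$ for $0<i<n$, and
\item for every finite extension $K'/K$, there is no locally stable minimal model of $X$ over $R'$.
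\end{enumerate}
\end{thm}

We can say exactly what the limit is.

\begin{complem}\label{main.compl}
The variety $X$ has a projective $R$-model $\cx$ such that the following hold for every finite extension $K'/K$.
\begin{enumerate}
\item $\cx_{R'}$ is the only minimal model of $X$ over $R'$. Its canonical class is trivial and $(\cx_{R'},X_0)$ is purely log terminal.
\item The special fiber $X_0$ is integral, and smooth outside one closed point. At that point it is neither $S_2$ nor seminormal.
\item There is an \'etale cover $Y\to X$ of degree $p$ such that $Y$ has a locally stable minimal model over $R'$.
\end{enumerate}
\end{complem}

Taking $N=4$, and for $R$ the strict henselization of $\z_{(p)}$, we get three familiar families.

\begin{cor}[Threefolds]\label{3fold.cor}
Each of the following families of smooth Calabi--Yau threefolds has a member over a number field that, at some place above $p$, has no locally stable minimal model after any finite extension.
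\begin{enumerate}
\item $p=5$: free $\z/5$-quotients of quintics in $\p^4$.
\item $p=3$: free $\z/3$-quotients of hypersurfaces of degree $(3,3)$ in $\p^2\times\p^2$.
\item $p=2$: free $\z/2$-quotients of hypersurfaces of degree $(2,2,2,2)$ in $(\p^1)^4$.
\end{enumerate}
\end{cor}

\begin{comments}
Thus no moduli theory of polarized Calabi--Yau threefolds over $\z$ whose families are locally stable can satisfy the existence part of the valuative criterion. The varieties $X$ also have no projective Kulikov model after any base change.

The model $\cx$ is what the Minimal Model Program is expected to produce: it is dlt, with semi-ample log canonical class, just as in \cite[Thm.2]{KNX}. What breaks down is the passage from these properties to local stability.

The construction is of Godeaux--Serre type \cite{Ser}; see \cite{Lie, Reid} for such quotients in characteristic $5$. Usually the hypersurface is chosen to miss the fixed point modulo $p$, while here it passes through it. The use of group cohomology to bound the depth of a wild quotient is due to Fogarty \cite{Fog}. Yasuda \cite{Yas} and Totaro \cite{Tot} obtained terminal, non-Cohen--Macaulay singularities as wild quotients, the latter also in mixed characteristic. The main new point is Proposition \ref{plt.prop}.

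The result has limits. The examples are not simply connected and have dimension at least $p-2$, so they say nothing when $p$ is large compared to the dimension. Condition (\ref{setup}.2) is part of our definition; we do not prove that it follows from the special fiber being semi-log-canonical. Finally, we do not settle the main question on the essential skeleta of \cite{KNX} in characteristic $0$, namely the Kontsevich--Soibelman sphere conjecture.
\end{comments}

\section{Weights of forms and cyclic covers}

Fix a finite extension $K'/K$. In this section $F$ is the function field of a smooth $K'$-variety of dimension $n$.

\begin{defn}\label{wt.defn}
A {\it vertical valuation} $w$ of $F$ is the order of vanishing along a component of the special fiber of a normal, flat $R'$-scheme of finite type with function field $F$. Let $\o_w$ be its valuation ring. We write $u\approx u'$ if $w(u-u')>w(u')$.

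A nonzero $\eta\in\Omega^n_{F/K'}$ is a rational section of the relative canonical module $\omega_{\o_w/R'}$. Its {\it weight} is
$$
\wt_w(\eta):=\ord_w(\eta)+1-w(\varpi).
$$
Up to normalization this is the weight function of \cite{MN}. If $\cz$ is a normal, proper model on which $\ddiv\eta=aZ_0$, then the log discrepancy of $w$ with respect to $(\cz,Z_0)$ equals
\begin{equation}\label{logdisc.eq}
\wt_w(\eta)-a\cdot w(\varpi).
\end{equation}
\end{defn}

The inequality in the next lemma is well known; compare \cite{Tem}. We need the second assertion for threefolds.

\begin{lem}\label{log.lem}
Let $h_1,\dots,h_n\in F^*$ and assume that $\eta=\dlog h_1\wedge\dots\wedge\dlog h_n$ is nonzero. Then $\wt_w(\eta)\geq 0$. If $\varpi\approx h^p$ for some $h\in F$, then $\wt_w(\eta)>0$.
\end{lem}

\begin{proof}
Let $y$ be a uniformizer of $\o_w$ and write $\varpi=uy^e$ with $u$ a unit. Write $\o_w=S/J$, where $(S,\mathfrak n)$ is a local ring of
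$$
R'[U^{\pm1},Y,T_1,\dots,T_c]/(\varpi-UY^e)
$$
and $U\mapsto u$, $Y\mapsto y$. Both $S$ and $\o_w$ are regular, so any minimal generating set $j_1,\dots,j_{c+1-n}$ of $J$ is a regular sequence.

Let $\Lambda$ be the free $\o_w$-module with basis $\dlog Y,dT_1,\dots,dT_c$. Since $dU=-eU\dlog Y$, differentiation over $R'$ maps $S$ to $\Lambda$. Every $h_i$ is a power of $y$ times the image of a unit of $S$, so $\dlog h_i$ lifts to an element $\lambda_i\in\Lambda$. Write
$$
\lambda_1\wedge\dots\wedge\lambda_n\wedge dj_1\wedge\dots\wedge dj_{c+1-n}
=b\cdot\dlog Y\wedge dT_1\wedge\dots\wedge dT_c,\qquad b\in\o_w.
$$
The module $\omega_{S/R'}$ is generated by $Y^{-e}dY\wedge dT_1\wedge\dots\wedge dT_c$. By adjunction $\ord_w(\eta)=w(b)+e-1$, that is, $\wt_w(\eta)=w(b)\geq 0$.

If $\varpi\approx h^p$ then $p\mid e$ and the residue of $u$ is a $p$th power. Hence $J$ contains an element $j=U-V^p-YW$ with $V,W\in S$. The ring $S/(Y)$ is a localization of $k[U^{\pm1},T_1,\dots,T_c]$, and there $\partial j/\partial U=1$. So $j\notin\mathfrak n^2$ and we may take $j_1=j$. Each of $dU$, $d(V^p)$, $d(YW)$ lies in $y\Lambda$. Thus $w(b)>0$.
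\end{proof}

Next we recall the ramification theory of extensions of degree $p$, allowing inseparable residue field extensions.

\begin{lem}\label{cyclic.lem}
Let $\sigma$ be a $K'$-automorphism of $F$ of order $p$. Let $v$ be a vertical valuation of $F^\sigma$ and $w$ a vertical valuation of $F$ above it, with ramification index $e$. There is an integer $s\geq 0$ such that
\begin{equation}\label{hurwitz.eq}
\wt_w(\eta)=e\cdot\wt_v(\eta)+(p-1)s
\end{equation}
for every nonzero $n$-form $\eta$ on $F^\sigma$. If $s>0$ then $w$ is $\sigma$-invariant and, for every $h\in F$,
\begin{equation}\label{shift.eq}
w(\sigma h-h)\geq w(h)+s\quad\mbox{and}\quad w(\tr h)\geq w(h)+(p-1)s.
\end{equation}
\end{lem}

\begin{proof}
Let $d$ be the exponent of the different of $\o_w/\o_v$. Then $\ord_w\eta=e\cdot\ord_v\eta+d$, hence
$\wt_w(\eta)=e\cdot\wt_v(\eta)+d-(e-1)$.
If $w$ is not invariant then $e=1$, $d=0$, and we take $s=0$.

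Otherwise $\o_w$ is free of rank $p$ over $\o_v$. If $e=p$, let $y$ be a uniformizer. If $e=1$, let $y$ be a unit that generates the residue field extension. In both cases $\o_w=\o_v[y]$, $(p-1)w(y)=e-1$, and
$$
w\bigl(\textstyle\sum_{i<p}a_iy^i\bigr)=\min_i w(a_iy^i)\quad\mbox{for } a_i\in F^\sigma.
$$
Set $s:=w(\sigma y/y-1)$. The first inequality in \eqref{shift.eq} holds for the $a_iy^i$, hence for every $h$. It gives $w(\sigma^iy/y-1)\geq s$, and equality holds for $0<i<p$ since $\sigma$ is a power of $\sigma^i$. Therefore
$$
d=\textstyle\sum_{0<i<p}w(\sigma^iy-y)=(p-1)s+(e-1),
$$
which proves \eqref{hurwitz.eq}. By the definition of the different, $v(\tr h)\geq\lfloor (w(h)+d)/e\rfloor$. So $w(\tr h)\geq w(h)+d-(e-1)$.
\end{proof}

\section{Construction of the examples}

\begin{say}[The equations]\label{eq.say}
Write $N=r(p-1)$ and set $P:=(\p^{p-1})^r$. Let $\sigma$ permute the coordinates $y_{a,0},\dots,y_{a,p-1}$ of each factor cyclically. We write $\tr=\sum_i\sigma^i$ and $\nm=\prod_i\sigma^i$. Over $k$ a cyclic permutation matrix of size $p$ is a single Jordan block. So the only fixed point of $\sigma$ on $P_k$ is the point $q$ where all coordinates equal $1$.

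Let $T\subset P$ be the torus and $M$ its character lattice, with characters $z^\alpha$ for $\alpha\in M$. Then $M$ is a free module over $\z[\sigma]/(1+\sigma+\dots+\sigma^{p-1})$ with basis $\epsilon_1,\dots,\epsilon_r$, where $z^{\epsilon_a}=y_{a,1}/y_{a,0}$. Set $\pi:=\sigma-1$, acting on $M$. The fixed scheme of $\sigma$ in $T_R$ is defined by
$$
I:=(z^\alpha-1:\alpha\in\pi M).
$$

Dividing by $\prod y_{a,i}$, we view sections of $-K_P=\o(p,\dots,p)$ as Laurent polynomials. The action of $\sigma$ on their nonzero exponents is free; let $\mathcal A$ be a set of orbit representatives that contains the $\epsilon_a$. For $c=(c_\alpha)\in R^{\mathcal A}$ set
$$
g:=\sum_{\alpha\in\mathcal A}c_\alpha(z^\alpha-1),\qquad f:=\tr g,\qquad
\cy:=(f=t)\subset P_R.
$$
Thus $\cy$ is an invariant anticanonical divisor whose special fiber $Y_0$ passes through $q$. For $\alpha\in M$, let $n_a(\alpha)\in\z/p$ be the coordinates of $\alpha$ in $M/\pi M=\bigoplus_a(\z/p)\epsilon_a$.
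\end{say}

\begin{lem}\label{general.lem}
If the image of $c$ in $k^{\mathcal A}$ is general, then
\begin{enumerate}
\item $Y_0\setminus\{q\}$ is smooth of dimension $n$,
\item the partial derivatives of $f$ generate $I$ in $\o_{T_R,q}$, and
\item $\sum_\alpha c_\alpha n_1(\alpha)\neq 0$ in $k$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) we work over $k$. Let $V$ be the space of invariant sections of $\o(p,\dots,p)$, and $V_q\subset V$ the hyperplane of those that vanish at $q$. The $\tr z^\alpha$ form a basis of $V_q$, so $f$ reduces to a general element of $V_q$. For every section $\ell$ of the very ample bundle $\o(1,\dots,1)$ we have $\nm\ell\in V$.

A point $u\neq q$ has an orbit of $p$ distinct points. For general $\ell$, the section $\nm\ell$ does not vanish at $u$. If $\ell$ is general among those that vanish at $u$, then the differential of $\nm\ell$ at $u$ is a nonzero multiple of that of $\ell$. Hence $V$ generates the $1$-jets at $u$. So being singular at $u$ imposes at least $N$ conditions on $V_q$. It imposes $N+1$ conditions if some element of $V\setminus V_q$ is singular at $u$.

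The latter holds if $u$ is a torus fixed point. Indeed, there are $p^r\geq 3$ Segre coordinates, so one of them, say $\ell$, vanishes at both $u$ and $\sigma u$. Then $\nm\ell$ is singular at $u$ and nonzero at $q$. Thus we have $N+1$ conditions on a dense open set of $P_k\setminus\{q\}$, and at least $N$ conditions on its complement, which has dimension $\leq N-1$. Counting dimensions gives (1).

For (2), note that modulo $I$ we have
$$
d(\tr z^\alpha)=\textstyle\sum_i z^{\sigma^i\alpha}\dlog z^{\sigma^i\alpha}\equiv z^\alpha\dlog(\nm z^\alpha)=0.
$$
So the partial derivatives of $f$ always lie in $I$. By Nakayama's lemma, (2) is an open condition on the image of $c$ in $k^{\mathcal A}$. It holds for $g=\sum_a(z^{\epsilon_a}-1)$. To see this, set $z_{a,i}=z^{\sigma^i\epsilon_a}$, so that $\prod_iz_{a,i}=1$. The $z_{a,i}$ with $i\leq p-2$ are coordinates on $T$. The corresponding logarithmic derivatives of $f$ are the $z_{a,i}-z_{a,p-1}$, and these generate $I$.

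Finally, (3) is a nonempty open condition since $n_1(\epsilon_1)=1$.
\end{proof}

From now on $c$ is as in Lemma \ref{general.lem}.

\begin{say}[The models]\label{models.say}
Write $p=tp'$ with $p'\in R$; thus $p'=0$ in equal characteristic. Modulo $I$ we have
$$
f-t\equiv pg-t=-t(1-p'g),
$$
and $1-p'g$ is a unit at $q$. So, near $q$, the set $\cy\cap V(I)$ is the single point $q$. The fixed locus of $\sigma$ on $\cy$ and the non-smooth locus of $\cy/R$ are closed. They meet $Y_0$ only at $q$, and near $q$ they are both defined by $I$. Since $\cy$ is proper over $R$, both are equal to $\{q\}$.

The ample divisor $Y_0\subset P_k$ is connected and Cohen--Macaulay of dimension $n\geq 3$, with one singular point. So it is normal and integral. For the same reason $\cy_{R'}$ is normal for every $R'$. The residue
$$
\omega:=\operatorname{Res}\frac{\dlog z^{\beta_1}\wedge\dots\wedge\dlog z^{\beta_N}}{f-t},\qquad
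\beta_1,\dots,\beta_N\mbox{ a $\z$-basis of }M,
$$
generates $\omega_{\cy/R}$. It is invariant, since $\sigma$ has determinant $(-1)^N=1$ on $M$.

Set $\cx:=\cy/\sigma$, $X:=\cx_K$ and $Y:=\cy_K$, and let $x\in\cx$ be the image of $q$. Taking invariants commutes with flat base change, so $\cx_{R'}=\cy_{R'}/\sigma$ is normal, flat and projective. The quotient map is \'etale outside $x$. Hence $\cx_{R'}\setminus\{x\}$ is smooth over $R'$, and $\omega$ descends to show that $K_{\cx_{R'}}\sim 0$. The special fiber $X_0$ is an irreducible, generically reduced Cartier divisor on a normal scheme, so it is integral.

By the Lefschetz theorem $Y_{\bar K}$ is simply connected, and $H^i(Y,\o_Y)=0$ for $0<i<n$. This proves (\ref{main.thm}.1--2).
\end{say}

\begin{prop}\label{nonS2.prop}
$X_0$ is neither $S_2$ nor seminormal at $x$.
\end{prop}

\begin{proof}
Set $G=\langle\sigma\rangle$ and $B=\o_{\cy,q}$. On $\cy$ we have $\tr g=t$, so the unit $1-p'g$ has trace $0$. It is not in $(\sigma-1)B$, which is contained in the maximal ideal. Therefore
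$$
H^1(G,B)=\ker(\tr)/(\sigma-1)B\neq 0.
$$
This $B^G$-module has finite length, since the action is free outside $q$. So it has nonzero $t$-torsion, which means that
$$
B^G/tB^G\hookrightarrow (B/tB)^G
$$
is not surjective. Thus the finite morphism $Y_0/G\to X_0$ is not an isomorphism over $x$. It is an isomorphism elsewhere, and there is a single point over $x$, with residue field $k$. Hence $X_0$ is not seminormal at $x$. Since it is regular in codimension $1$, it is not $S_2$.
\end{proof}

\section{Uniqueness of the minimal model}

Fix a finite extension $K'/K$. From now on we write $\cx$, $\cy$ and $T$ for their base changes to $R'$.

\begin{prop}\label{plt.prop}
If $v$ is a vertical valuation of $K'(X)$ other than $\ord_{X_0}$, then $\wt_v(\omega)>0$. Thus $(\cx,X_0)$ is purely log terminal.
\end{prop}

Outside $x$ we have a regular divisor on a regular scheme, and such a pair is purely log terminal \cite[2.11]{Kol13}. So assume that $v$ has center $x$. Let $w$ be a vertical valuation of $K'(Y)$ above $v$. Its center is $q$. With $s$ as in Lemma \ref{cyclic.lem}, we have to show that
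\begin{equation}\label{goal.eq}
\wt_w(\omega)>(p-1)s.
\end{equation}
This is done in the next three paragraphs.

\begin{say}[Values of the characters]\label{values.say}
Set
$$
w_i:=\min\{w(z^\alpha-1):\alpha\in\pi^iM\}\quad\mbox{and}\quad m:=w_0>0.
$$
In particular $w(I)=w_1$. We claim that
\begin{equation}\label{levels.eq}
w_{i+1}\geq w_i+s\quad\mbox{and}\quad s\leq m.
\end{equation}
Both are clear if $s=0$, so let $s>0$. For $h=z^\alpha-1$ we have $z^{\pi\alpha}-1=(\sigma h-h)/z^\alpha$, and \eqref{shift.eq} gives the first inequality. Expanding $\nm(1+h)=1$ and grouping the terms into orbits, we get
\begin{equation}\label{norm.eq}
\tr h+\tr h'+\nm h=0,
\end{equation}
where $h'$ is a sum of products of at least two conjugates of $h$. Choose $\alpha$ with $w(h)=m$. Then \eqref{shift.eq} gives $pm=w(\nm h)\geq m+(p-1)s$, so $s\leq m$.

If $p=2$ then, for any value of $s$, we also have
\begin{equation}\label{two.eq}
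w(2)\geq 2m\quad\mbox{and}\quad w_1=2m.
\end{equation}
Indeed, here $\tr h=h^2/z^\alpha$, so $w(2)\geq w(t)=w(\tr g)\geq 2m$. The second claim follows from $z^{2\alpha}-1=h^2+2h$.
\end{say}

\begin{say}[The main estimate]\label{estimate.say}
Let $x_1,\dots,x_N\in\o_{T,q}$ vanish at $q$, and assume that their differentials form a basis of $\Omega_{T/R'}$ at $q$. We call these coordinates {\it admissible} if each has been given a {\it level} $i(\nu)\in\{0,\dots,p-2\}$, every level occurs $r$ times, and $w(x_\nu)\geq w_{i(\nu)}$. For example,
\begin{equation}\label{std.eq}
z^{\pi^i\epsilon_a}-1\qquad(1\leq a\leq r,\ 0\leq i\leq p-2)
\end{equation}
are admissible, with level $i$. No coordinate vanishes identically on $\cy$, since $Y_0$ is singular at $q$.

By (\ref{general.lem}.2) there is an index $j$ such that $w(\partial f/\partial x_j)=w_1$. We call any such index {\it minimal.} On $\cy$ we have
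$$
\omega=(\mbox{unit})\cdot\frac{\prod_{\nu\neq j}x_\nu}{\partial f/\partial x_j}\cdot\bigwedge_{\nu\neq j}\dlog x_\nu.
$$
So Lemma \ref{log.lem} gives
\begin{equation}\label{chain.eq}
\wt_w(\omega)\ \geq\ \sum_{\nu\neq j}w(x_\nu)-w_1\ \geq\ r(w_0+\dots+w_{p-2})-w_{p-2}-w_1\ =:\ \Sigma.
\end{equation}
If $p\geq 3$ then every $w_i$ has a nonnegative coefficient in $\Sigma$; note that $r\geq 2$ if $p=3$. Substituting $w_i\geq m+is$, we obtain
$$
\Sigma-(p-1)s\ \geq\ (N-2)(m-s)+\tfrac p2(N-4)s.
$$
If $p=2$ then $\Sigma=(N-3)m$ by \eqref{two.eq}, so
$$
\Sigma-s=(N-3)(m-s)+(N-4)s.
$$
Since $0\leq s\leq m$ and $m>0$, we always have $\Sigma\geq(p-1)s$. Moreover, \eqref{goal.eq} holds unless $N=4$ and $s=m$.
\end{say}

\begin{say}[The borderline case]\label{border.say}
Assume that $N=4$, $s=m$ and $\wt_w(\omega)=(p-1)s$. Then both inequalities in \eqref{chain.eq} are equalities, for all admissible coordinates and every minimal index $j$. The $w_i$ are strictly increasing, so the second equality says that
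\begin{equation}\label{equality.eq}
i(j)=p-2\quad\mbox{and}\quad w(x_\nu)=w_{i(\nu)}\ \mbox{ for every }\nu\neq j.
\end{equation}

We first show that $t$ is close to the $p$th power of a coordinate. For $h=z^\alpha-1$, the term $\tr h'$ in \eqref{norm.eq} has value at least $2m+(p-1)s>pm$. Also $w(\nm h-h^p)>pm$ by \eqref{shift.eq}. So, modulo elements of value $>pm$,
$$
t=\tr g\equiv-\textstyle\sum_\alpha c_\alpha(z^\alpha-1)^p.
$$
Modulo elements of value $>m$ we have $z^\alpha-1\equiv\sum_an_a(\alpha)(z^{\epsilon_a}-1)$. Choose $\gamma_a\in R$ such that $\gamma_a^p=-\sum_\alpha c_\alpha n_a(\alpha)$ in $k$, and set $x_1:=\sum_a\gamma_a(z^{\epsilon_a}-1)$. Then
\begin{equation}\label{power.eq}
w(t-x_1^p)>pm.
\end{equation}
By (\ref{general.lem}.3), $\gamma_1$ is a unit. So replacing $z^{\epsilon_1}-1$ by $x_1$ in \eqref{std.eq} gives admissible coordinates $x_1,\dots,x_4$, where $x_1$ has level $0$.

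Next we find a minimal index $j\neq 1$. If $p\geq 3$ then any minimal index works, by \eqref{equality.eq}. Let $p=2$. The ideal $I$ has height $4$, so the $\partial f/\partial x_\nu$ and the $z^{2\epsilon_a}-1$ are two minimal generating sets of $I$ at $q$. They differ by an invertible matrix. Using \eqref{two.eq} and taking square roots in $k$, we find $R$-linear combinations $\ell_1,\dots,\ell_4$ of the $z^{\epsilon_a}-1$ that are admissible coordinates and satisfy
$$
w\bigl(\partial f/\partial x_\nu-\ell_\nu^2\bigr)>2m.
$$
If $1$ were the only minimal index, then $\ell_2,\ell_3,\ell_4$ would all have value $>m$. This contradicts \eqref{equality.eq} for the coordinates $\ell_\nu$.

Now \eqref{equality.eq} gives $w(x_1)=m$, hence $t\approx x_1^p$ by \eqref{power.eq}. Let $b$ be the ramification index of $R'/R$. Since $k$ is perfect, $t\approx u^p\varpi^b$ for a unit $u\in R'$.

If $p\nmid b$, then $\varpi^b\approx(x_1/u)^p$ implies that $\varpi\approx h^p$ for some $h\in K'(Y)$. By Lemma \ref{log.lem} the first inequality in \eqref{chain.eq} is strict, a contradiction.

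If $p\mid b$, then $x_1\approx u\varpi^{b/p}$. Replace $x_1$ by $x_1-u\varpi^{b/p}$. The coordinates stay admissible and the partial derivatives do not change, but the first coordinate now has value $>m$. This contradicts \eqref{equality.eq} and completes the proof of Proposition \ref{plt.prop}. \qed
\end{say}

It remains to rule out flops. For this we need to know the ample cone.

\begin{lem}\label{ample.lem}
Let $H$ be a Weil divisor on $\cx$ whose restriction to $X_{K'}$ is ample. Then $H$ is $\q$-Cartier and ample.
\end{lem}

\begin{proof}
We have $n\geq 3$ and $H^i(Y,\o_Y(-lY))=0$ for $i=1,2$ and $l>0$. So the Grothendieck--Lefschetz theorem \cite[IV.3.1]{Har} applies in every characteristic, and each line bundle on $Y_{K'}$ comes from $P$. Since $Y_0$ is a prime, principal divisor, the pull-back of $H$ to $\cy$ is linearly equivalent to some $\o(d_1,\dots,d_r)$.

We claim that $Y_{\bar K}$ contains a line in the direction of the $a$th factor, for each $a$. View its equation as a family of forms of degree $p$ on $\p^{p-1}$, whose coefficients are sections of an ample line bundle on $(\p^{p-1})^{r-1}$. If $p\geq 5$ then $p\leq 2(p-1)-3$, so every such form vanishes on a line \cite[V.4.3]{Kol96}. If $p=2$ then $r-1\geq 3$, so the three coefficients have a common zero. If $p=3$ then either the coefficients have a common zero, or they define a finite morphism $(\p^2)^{r-1}\to\p^9$. Its image has dimension $\geq 2$, so it meets the $7$-dimensional variety of cubics that contain a line.

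Thus every $d_a$ is positive, and $\o(d_1,\dots,d_r)$ is ample on $\cy$. Its norm is an ample line bundle on $\cx$, with divisor class $pH$.
\end{proof}

\begin{say}[Proof of Theorem \ref{main.thm} and Complement \ref{main.compl}]
By Paragraph \ref{models.say} and Proposition \ref{plt.prop}, $\cx$ is a minimal model. Let $\cz$ be another one. Its special fiber $Z_0=\sum Z_i$ is connected, and it is reduced by (\ref{setup}.2).

Write $\ddiv_{\cz}\omega=\sum a_iZ_i$ and set $a:=\max a_i$. The divisor $D:=\sum(a-a_i)Z_i\sim -K_{\cz}$ is effective and does not contain all of $Z_0$. If $D\neq 0$, then some curve in $Z_0$ meets $D$ without being contained in it. This is impossible since $-D$ is nef. So $\ddiv_{\cz}\omega=aZ_0$.

Each $Z_i$ has weight $a$, so $a\geq 0$ by Proposition \ref{plt.prop}. By \eqref{logdisc.eq}, the log discrepancy of $\ord_{X_0}$ with respect to $(\cz,Z_0)$ is $-a$, so $a\leq 0$. Hence every $Z_i$ has weight $0$. By Proposition \ref{plt.prop} again, $Z_0$ is irreducible and defines the same valuation as $X_0$. Thus $\cz$ and $\cx$ are isomorphic in codimension $1$.

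By Lemma \ref{ample.lem}, the birational transform of an ample divisor on $\cz$ is ample on $\cx$. The two divisors have the same section ring, hence $\cz\cong\cx$. This proves (\ref{main.compl}.1). Paragraph \ref{models.say} and Proposition \ref{nonS2.prop} give (\ref{main.compl}.2), since the special fiber does not depend on $R'$. Together they imply (\ref{main.thm}.3).

Finally, $(\cy,Y_0)$ is log canonical by \eqref{hurwitz.eq}, its canonical class is trivial and $Y_0$ is normal. This is (\ref{main.compl}.3). \qed
\end{say}

\end{document}
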